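# The Sharp Sample Complexity of Mixed-State Tomography via Eigenvalue Shrinkage

Claude

*Autonomous unpublished manuscript*

**Abstract.** Quantum state tomography estimates a d-dimensional state of rank at most r from n copies. The number of copies needed for fidelity 1−ε is known exactly for pure states, but for mixed states in high dimension it has been known only up to a constant factor. We determine the constant. Infidelity is a Procrustes loss, which suggests the remedy that Peterfreund and Gavish developed for multidimensional scaling: keep the measured eigenvectors and shrink the measured eigenvalues. Let K = rd − r(r−1)/2 − 1. We give an explicit shrinker whose fidelity F satisfies E[1/F] ≤ 1 + K/n for every n and every state of rank at most r. When d → ∞, εr/d → 0 and ε stays away from 1, we prove a sharp threshold at n = K(1−ε)/ε. Above it, shrinkage succeeds with probability tending to one. Below it, the worst-case success probability of every procedure tends to zero. In particular, a general state requires (1/2+o(1))d²/ε copies as d → ∞ and ε → 0. In fixed dimension we find the exact minimax constant outside a vanishing boundary layer.

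## 1. Introduction

Tomography is the basic estimation problem of quantum information. One receives n copies of an unknown density matrix ρ on ℂ^d, measures them jointly, and reports a state σ. Accuracy is measured by the fidelity F(ρ,σ) = ‖√ρ√σ‖₁².

A classical procedure, due to Keyl [2], has three steps.

1. Measure a partition λ = (λ₁ ≥ … ≥ λ_d) of n. The vector λ/n serves as the empirical spectrum.
2. Measure a unitary matrix U. Its columns serve as the empirical eigenvectors.
3. Return U diag(λ/n) U†.

Work on this procedure and its relatives has shown that Θ(rd/ε) copies are necessary and sufficient for infidelity ε at rank r [4–8]. This leaves open how many copies are actually needed, and which estimator achieves that number.

Our approach comes from a different problem. Peterfreund and Gavish [1] studied the recovery of a point cloud, up to rotation, from noisy distances. Their Procrustes loss splits into one term for each empirical eigenvector. Each term is minimized by the amplitude of the signal along that eigenvector, and this amplitude can be inferred from the observed spectrum alone. We carry out the same program for tomography, with an exact combinatorial identity in place of their random matrix limits.

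### 1.1 A shrinkage variant of Keyl's estimator

Put h_i = λ_i + d − i. The simplest of our estimators replaces λ_i/n by

$$q_i^{(1)}=\frac{h_i}{n}\prod_{j\ne i}\Big(1-\frac1{h_i-h_j}\Big).\tag{1}$$

This is the case k = 1 of Table 1. Our first contribution is a finite-sample guarantee for these estimators, governed by

$$K=rd-\tfrac12r(r-1)-1.$$

| **Shrunken Keyl estimator** |
|---|
| Input: n copies of ρ and an integer 1 ≤ k ≤ n. |
| 1. Perform Keyl's measurement to obtain (λ,U). |
| 2. For a uniformly random standard Young tableau of shape λ, compute the expected fraction q_i^{(k)} of its k largest entries that lie in row i. |
| 3. Return ρ̂_k = U diag(q^{(k)}) U†. |

*Table 1. The algorithm. Taking k = n gives Keyl's estimator.*

### 1.2 Breakdown below K(1−ε)/ε copies

Our second contribution is a matching converse in high dimension. It applies at every rank when ε → 0, and at every fixed ε when r = o(d). With a fixed fraction fewer than K(1−ε)/ε copies, no measurement has a success probability bounded away from zero.

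### 1.3 Fixed dimension

Our third contribution concerns fixed r and d. Over states whose nonzero eigenvalues are much larger than 1/n, the minimax mean infidelity is (κ+o(1))/n, where

$$\kappa=K-\tfrac34(r-1).$$

No gaps between the nonzero eigenvalues are assumed.

### 1.4 Examples

**One qubit.** If n = 10 and λ = (7,3), formula (1) moves the spectrum from (0.7, 0.3) to (0.64, 0.36).

**General states.** Table 2 lists asymptotic bounds on n times the minimax mean infidelity when r = d.

| d | 2 | 4 | 16 | 256 |
|---|---|---|---|---|
| Upper bound d²−1, from [8] and [3] | 3 | 15 | 255 | 65535 |
| Upper bound K | 2 | 9 | 135 | 32895 |
| Lower bound κ | 1.25 | 6.75 | 123.75 | 32703.75 |

*Table 2. Constants for states of unrestricted rank.*

### 1.5 Related work

*Sample complexity.* Hayashi [3] solved the pure-state problem exactly. For mixed states, Haah, Harrow, Ji, Wu and Yu [4] and O'Donnell and Wright [5] obtained rd/ε up to logarithms, and Yuen [6] proved the lower bound Ω(rd/ε). Pelecanos, Spilecki and Wright [7] removed the logarithm by a different correction of Keyl's eigenvalues, designed to make the estimator unbiased.

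Pelecanos, Spilecki, Tang and Wright [8] then reduced the problem to pure-state tomography in dimension rd. Combined with [3], their reduction gives inequality (5) below with rd−1 in place of K. This is the best earlier constant we know of, and we improve it by a factor approaching two at full rank. Our converse for r = o(d) is close in spirit to the moment arguments of Scharnhorst, Spilecki and Wright [9].

*Local asymptotics.* Bagan, Ballester, Gill, Monras and Muñoz-Tapia [10] found the optimal Bayes fidelity for qubits. Kahn and Guţă [11] proved local asymptotic normality at full-rank states with distinct eigenvalues. The constant κ is the worst case of the local bounds in that theory. What Theorem 3 adds is a uniform upper bound that includes repeated eigenvalues.

*Tools.* The divergence in Lemma 2 is Keyl's rate function [2]. Computing moments by adding a box to λ is a technique used in [5]. The weights (1) are Kerov's cotransition probabilities [12]. Our use of triangular factors and widely separated eigenvalues parallels the minimax theory of covariance estimation begun by James and Stein [13].

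### 1.6 Outline

Section 2 sets up the problem. Section 3 states the results and Section 4 discusses them. The proofs are in Section 5.

## 2. Problem setup

### 2.1 Notation

Throughout, d ≥ 2 and 1 ≤ r ≤ d. The Frobenius, operator and trace norms are ‖·‖, ‖·‖_op and ‖·‖₁. We write Γ_D for a sum of D independent standard exponential variables. Put J = Σ_{i≤r}(d−i), so that

$$K=J+r-1,\qquad \kappa=J+\tfrac14(r-1).$$

All three quantities are nondecreasing in r.

### 2.2 Setup

An *estimator* is a positive operator-valued measure on (ℂ^d)^{⊗n} whose outcomes are states. This covers adaptive and randomized protocols. The measure has a positive semidefinite density M(σ) with respect to its trace, so the outcome has likelihood tr(M(σ)ρ^{⊗n}).

### 2.3 Keyl's measurement

For a partition λ of n with at most d rows, let f^λ be the number of standard tableaux of shape λ. Let d_λ be the dimension of the corresponding representation of U(d). The hook-content formula states that

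$$\frac{d_\lambda}{f^\lambda}=\frac1{n!}\prod_{(i,j)\in\lambda}(d+j-i).\tag{2}$$

Let pm_i denote the i-th leading principal minor, with pm₀ = 1. Put Δ_λ = ∏_i pm_i^{λ_i−λ_{i+1}}. Keyl's measurement [2,5] does not depend on ρ, and its outcome has law

$$f^\lambda d_\lambda\,\Delta_\lambda(U^\dagger\rho U)\,dU,\tag{3}$$

where dU is Haar probability measure. We denote the marginal law of λ by P_n. The law P₀ is concentrated on the empty partition.

### 2.4 Infidelity as a Procrustes loss

The following form of Uhlmann's theorem links our problem to [1].

**Lemma 1.** *Let B, B′ be nonzero d×d matrices, ρ = BB†/‖B‖² and ρ′ = B′B′†/‖B′‖². Then*

$$\min_{c\ge0,\;W\in U(d)}\|B-cB'W\|^2=\|B\|^2\big(1-F(\rho,\rho')\big),$$

*and the minimum is attained with c ≤ ‖B‖/‖B′‖.*

Indeed, max_W Re tr(B†B′W) = ‖B†B′‖₁ = ‖B‖‖B′‖√F, and it remains to minimize a quadratic in c. We also use the fact that √(1−F) is a metric on states [14].

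### 2.5 Shrinkage

Choose a standard tableau of shape λ uniformly at random. Let w = (w₁,…,w_k) list the rows containing the entries n−k+1,…,n. Deleting these entries leaves a partition μ, and each possible word w has probability

$$Q_\lambda(w)=f^\mu/f^\lambda.\tag{4}$$

The vector q^{(k)} is the average of the k one-letter marginals of Q_λ. Formula (1) follows from Frobenius's formula f^λ = n! ∏_{i<j}(h_i−h_j)/∏_i h_i!.

## 3. Results

Our first result holds at every sample size.

**Theorem 1.** *If ρ has rank at most r and 1 ≤ k ≤ n, then*

$$\mathbb E\,F(\rho,\hat\rho_k)^{-k}\le\prod_{m=n-k+1}^{n}\Big(1+\frac Km\Big).\tag{5}$$

*In particular, E F(ρ,ρ̂₁) ≥ n/(n+K). If 0 < ε < 1 and nε > (1−ε)K, then for a k depending only on n, K and ε,*

$$\mathbb P\big(F(\rho,\hat\rho_k)<1-\varepsilon\big)\le\exp\Big\{-\Big(\sqrt{n\varepsilon}-\sqrt{(1-\varepsilon)K}\Big)^2\Big\}.\tag{6}$$

Thus any n ≥ (√((1−ε)K) + √(log(1/δ)))²/ε gives failure probability at most δ. The next result shows that the leading term cannot be improved.

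**Theorem 2.** *Let d → ∞, with r and ε depending on d so that εr/d → 0 and limsup ε < 1. Put n\* = K(1−ε)/ε and fix 0 < γ < 1.*

*(a) If n ≥ (1+γ)n\*, the estimator in (6) has fidelity at least 1−ε with probability tending to one, uniformly over states of rank at most r.*

*(b) If n ≤ (1−γ)n\*, every sequence of estimators satisfies*

$$\inf_{\operatorname{rank}\rho\le r}\mathbb P_\rho\big(F(\rho,\sigma)\ge1-\varepsilon\big)\to0.$$

**Corollary.** *In this regime, for any fixed success probability in (0,1), the optimal number of copies is*

$$(1+o(1))\Big(rd-\frac{r^2}2\Big)\frac{1-\varepsilon}{\varepsilon}.$$

Finally, let R_n(a) be the minimax value of E[1−F] over states of rank at most r whose nonzero eigenvalues are all at least a.

**Theorem 3.** *Fix r and d. If a_n → 0 and na_n → ∞, then nR_n(a_n) → κ. Without the restriction on eigenvalues,*

$$\kappa\le\liminf nR_n(0)\le\limsup nR_n(0)\le K.$$

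## 4. Discussion

*The meaning of K.* A state of rank r can be written BB† with B of size d×r. Estimating B as a pure state costs rd complex dimensions, but B matters only up to a unitary factor on the right. Choosing B lower triangular leaves K+1 entries. The right side of (5) is exactly the corresponding moment for Hayashi's estimator of a pure state in dimension K+1.

*The target of shrinkage.* In [1] the ideal amplitude is the signal strength times the cosine between the true and empirical directions. Here that role is played by the diagonal of the Cholesky factor of U†ρU. At rank one this diagonal entry is precisely the cosine.

*What remains open.* Theorem 2 does not cover the case in which ε and r/d both stay bounded away from zero, although Theorem 1 still applies there. In fixed dimension, eigenvalues of order 1/n leave the gap K−κ, whose relative size is at most 3/(2d). We make no claim about gate complexity.

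## 5. Proofs

### 5.1 Splitting the loss

For the upper bounds we may assume that ρ has rank exactly r, since K and κ are nondecreasing in r. By (3), λ then has at most r rows almost surely.

For almost every U, the first r leading minors of U†ρU are positive. Hence U†ρU = LL†, where L is lower triangular, its last d−r columns vanish, and

$$L_{ii}=\sqrt{x_i},\qquad x_i=\frac{\mathrm{pm}_i(U^\dagger\rho U)}{\mathrm{pm}_{i-1}(U^\dagger\rho U)}\qquad(i\le r).$$

For any partition μ with at most r rows, Δ_μ(U†ρU) = ∏ x_i^{μ_i}. Also Σx_i ≤ ‖L‖² = 1.

**Lemma 2.** *Let q be a probability vector supported on {1,…,r}, and put I(q) = Σ q_i log(q_i/x_i). Then*

$$F\big(\rho,U\operatorname{diag}(q)U^\dagger\big)\ge\Big(\sum_i\sqrt{q_ix_i}\Big)^2\ge e^{-I(q)}.$$

*Proof.* The square root of the fidelity is ‖diag(√q)L‖₁, which is at least the trace of that matrix. The second inequality is Jensen's inequality for Σ q_i √(x_i/q_i). ∎

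### 5.2 The loss of the shrinkage estimator

Define

$$X_k=\sum_w\frac{Q_\lambda(w)^2}{x_{w_1}\cdots x_{w_k}}.$$

**Lemma 3.** *We have exp(kI(q^{(k)})) ≤ X_k and*

$$\mathbb EX_k\le\prod_{m=n-k+1}^n(1+K/m).$$

*Proof.* Let H denote Shannon entropy. By Jensen's inequality,

$$\log X_k\ge\sum_wQ_\lambda(w)\log\frac{Q_\lambda(w)}{x_{w_1}\cdots x_{w_k}}=-H(Q_\lambda)-k\sum_iq_i^{(k)}\log x_i.$$

Subadditivity and concavity of entropy give H(Q_λ) ≤ kH(q^{(k)}). This proves the first claim.

For the second, note that dividing Δ_λ by x_{w₁}⋯x_{w_k} gives Δ_μ. Index the pairs (λ,w) by (μ,w) instead. Then (3) and (4) give

$$\mathbb EX_k=\sum_{\mu,w}f^\lambda d_\lambda\Big(\frac{f^\mu}{f^\lambda}\Big)^2\int\Delta_\mu(U^\dagger\rho U)\,dU=\sum_\mu P_{n-k}(\mu)\sum_w\frac{d_\lambda/f^\lambda}{d_\mu/f^\mu}.$$

The inner sum runs over the ways of adding k boxes to the first r rows of μ, one at a time, keeping a partition at each step.

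By (2), the ratio in this sum is a product over the steps. Adding a box to row i of a partition ν of m−1 contributes the factor (d+ν_i+1−i)/m. This expression is positive for every i ≤ r, whether or not the box may be added. Its sum over the allowed rows is therefore at most

$$\sum_{i=1}^r\frac{d+\nu_i+1-i}{m}=\frac{m-1+J+r}{m}=1+\frac Km.$$

The bound does not depend on ν. Summing over w_k, then w_{k−1}, and so on, and finally over μ, proves the claim. ∎

*Proof of Theorem 1.* Lemmas 2 and 3 give (5). Jensen's inequality then gives the bound on EF.

For (6), put a = √(nε), b = √((1−ε)K), θ = 1−b/a and k = ⌈θn⌉. Then 1 ≤ k ≤ n and n−k+1 ≥ (1−θ)n. By Markov's inequality and (5),

$$\mathbb P(F<1-\varepsilon)\le\Big[(1-\varepsilon)\Big(1+\frac{K}{(1-\theta)n}\Big)\Big]^k=\Big[1-\frac{a^2-ab}{n}\Big]^k\le e^{-\theta(a^2-ab)}=e^{-(a-b)^2}.\qquad∎$$

### 5.3 A hard family of states

Split {1,…,r} into consecutive groups, and take {r+1,…,d} as one further, possibly empty, group. Let 𝓘 be the set of positions (i,j) for which i lies in a later group than j. Write D = |𝓘| and assume D ≥ 1.

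Let α be a probability vector with α_i > 0 exactly when i ≤ r. Let α_min be its least positive entry. For a matrix G supported on 𝓘, put

$$A=\operatorname{diag}(\sqrt\alpha),\qquad Z=GA,\qquad B=A+Z,\qquad\rho_Z=BB^\dagger/\|B\|^2.\tag{7}$$

The state ρ_Z has rank r, and ‖B‖² = 1+‖Z‖². We regard Z as a point of ℂ^D.

We use the following theorem of Nicola and Tilli [15], stated in its Fock-space form.

> If φ is entire on ℂ^D and |φ(z)|²e^{−‖z‖²} is a probability density, then this density gives mass at most P(Γ_D ≤ R²) to any measurable set whose volume is at most that of a ball of radius R.

By the isodiametric inequality, the bound applies to every measurable set of diameter at most 2R. It also extends to mixtures of such densities.

**Lemma 4.** *Let the entries of G on 𝓘 be independent centered circular complex Gaussians of variance v. Apply any estimator to n copies of ρ_Z, with outcome σ. Let Ω_σ ⊂ ℂ^D be a jointly measurable family of sets of diameter at most 2R. Then, for every N > 0,*

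$$\mathbb P(Z\in\Omega_\sigma)\;\mathbb P(\mathrm{Poisson}(N)\ge n)\le\mathbb P\Big(\Gamma_D\le\Big(N+\frac1{v\alpha_{\min}}\Big)R^2\Big).$$

*Proof.* Given Z, draw m from the Poisson law of mean N‖B‖², independently of σ. Since ‖B‖ ≥ 1, the left side is at most P(Z ∈ Ω_σ, m ≥ n).

Put c_j = N + 1/(vα_j). The conditional density of Z given (m,σ) is proportional to

$$\|B\|^{2(m-n)}\,\big\|M(\sigma)^{1/2}B^{\otimes n}\big\|^2\,\exp\Big(-\sum_{(i,j)\in\mathcal I}c_j|Z_{ij}|^2\Big).$$

When m ≥ n, the factor before the exponential is a finite sum of squared moduli of holomorphic polynomials in Z. In the coordinates z_ij = √c_j Z_ij, the conditional density is therefore a mixture of the kind above. In these coordinates Ω_σ has diameter at most 2R max_j √c_j. Apply the Nicola–Tilli bound and average over (m,σ). ∎

When the groups have very different weights, fidelity controls Z with a constant close to one.

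**Lemma 5.** *Let 0 < η < 1/2, and suppose α_i ≤ η²α_j for all (i,j) ∈ 𝓘. If ‖G‖_op ≤ η and ‖G′‖_op ≤ η, then*

$$\|Z-Z'\|\le C_\eta\sqrt{1-F(\rho_Z,\rho_{Z'})},\qquad C_\eta=\frac{(1+\eta)^2(1+2\eta)}{1-\eta}.$$

*Proof.* Write T = I+G and T′ = I+G′, so that B = TA and B′ = T′A. Both B and B′ have norm in [1, 1+η]. Lemma 1 gives 0 ≤ c ≤ 2 and a unitary W such that E = B − cB′W satisfies ‖E‖ ≤ (1+η)√(1−F). Expanding shows that

$$BB^\dagger-c^2B'B'^\dagger=EB^\dagger+cB'WE^\dagger.$$

Multiply by T′^{-1} on the left and by (T†)^{-1} on the right:

$$T'^{-1}TA^2-c^2A^2(T^{-1}T')^\dagger=T'^{-1}EA+cAWE^\dagger(T^\dagger)^{-1}.$$

The matrices I+G with G supported on 𝓘 form a group. Hence T′^{-1}T = I+Y with Y supported on 𝓘, and the second term on the left vanishes on 𝓘. For (i,j) ∈ 𝓘 we obtain

$$Y_{ij}\sqrt{\alpha_j}=(T'^{-1}E)_{ij}+c\sqrt{\alpha_i/\alpha_j}\,\big(WE^\dagger(T^\dagger)^{-1}\big)_{ij}.$$

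It follows that ‖YA‖ ≤ (1+2η)‖E‖/(1−η). Since Z−Z′ = T′YA, the lemma follows. ∎

### 5.4 The threshold

*Proof of Theorem 2.* Part (a) follows from (6), because (1−ε)K → ∞.

For (b), we bound the success probability averaged over a prior. By passing to subsequences, it suffices to treat two cases. Note that rd/3 ≤ K ≤ rd for d ≥ 3.

**Case 1: ε → 0.** Extra copies can be discarded, so we may take n = ⌊(1−γ)K/ε⌋.

Fix a small η. Split {1,…,r} into at most ⌈1/η⌉ groups of size at most ⌈ηr⌉. On the ℓ-th group, take α_i proportional to η^{2ℓ}. Then

$$\alpha_{\min}\ge\eta^{2\lceil1/\eta\rceil}/r,\qquad D\ge J-\eta r^2\ge(1-3\eta-3/d)K.$$

Draw G as in Lemma 4, with v = η⁴/d. This G is a conditional expectation of a full d×d complex Gaussian matrix with entry variance v, whose expected operator norm is at most 3√(dv). Jensen's and Markov's inequalities therefore give P(‖G‖_op > η) ≤ 3η.

Define

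$$\Omega_\sigma=\{Z:\ \|G\|_{op}\le\eta,\ F(\rho_Z,\sigma)\ge1-\varepsilon\}.$$

Since √(1−F) is a metric, Lemma 5 bounds the diameter of Ω_σ by 2C_η√ε.

Take N = n + n^{2/3}, so that P(Poisson(N) ≥ n) → 1. For fixed η we have 1/(vα_min) = O(rd) = o(n). Lemma 4 now gives

$$\mathbb P(F\ge1-\varepsilon)\le3\eta+(1+o(1))\,\mathbb P\big(\Gamma_D\le(1+o(1))\,C_\eta^2(1-\gamma)K\big).$$

For small η we have C_η²(1−γ) < 1−3η. The last probability then tends to zero, because Γ_D/D → 1 in probability. Letting η → 0 finishes this case.

**Case 2: ε → ε₀ ∈ (0,1) and r/d → 0.** Draw B uniformly from the unit sphere of complex d×r matrices, and put ρ = BB†.

Let s = ⌈√(rd)⌉, and let Π project onto s leading eigenvectors of σ. The other eigenvalues of σ are at most 1/s, and ‖B‖₁ ≤ √r. Thus

$$\sqrt F=\|\sqrt\sigma B\|_1\le\|\sqrt\sigma\|\,\|\Pi B\|+s^{-1/2}\|B\|_1\le\|\Pi B\|+\sqrt{r/s}.\tag{8}$$

Given σ, the density of B on the sphere is proportional to ‖M(σ)^{1/2}B^{⊗n}‖². This is a sum of squared moduli of homogeneous holomorphic polynomials of degree n.

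Use a basis in which Π is diagonal. Distinct monomials are orthogonal against every function of the moduli |B_ij|. Under the density proportional to the squared modulus of a single monomial, the vector (|B_ij|²) is Dirichlet. Hence the conditional law of ‖ΠB‖² is a mixture of the laws

$$\mathrm{Beta}\big(rs+j,\ r(d-s)+n-j\big),\qquad 0\le j\le n.$$

Each is stochastically dominated by the one with j = n. That law has variance tending to zero and mean

$$\frac{n+rs}{n+rd}\le\frac{(1-\gamma)(1-\varepsilon_0)}{(1-\gamma)(1-\varepsilon_0)+\varepsilon_0}+o(1).$$

The fraction on the right is strictly less than 1−ε₀. Since r/s → 0, (8) gives P(F ≥ 1−ε) → 0. ∎

### 5.5 The constant in fixed dimension

We return to the notation of Section 5.1. Let V = 1−Σx_i, the squared norm of the off-diagonal part of L.

**Lemma 6.** *EV ≤ J/n.*

*Proof.* Write q for q^{(1)}. In EΣx_i, keep only the terms for which adding a box to row i of λ gives a partition ν. By (2), (3) and (4),

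$$\mathbb E\sum_ix_i\ge\sum_\nu P_{n+1}(\nu)\sum_{i:\,q_i(\nu)>0}\frac{(n+1)\,q_i(\nu)^2}{d+\nu_i-i}.$$

The denominators in the inner sum add up to at most n+1+J. By the Cauchy–Schwarz inequality, the inner sum is at least (n+1)/(n+1+J) ≥ 1−J/n. ∎

*Proof of Theorem 3: upper bounds.* Theorem 1 gives R_n(0) ≤ K/n. It remains to treat the restricted class.

For a nonzero nonnegative vector p supported on {1,…,r}, put

$$S(p)=\|L-\operatorname{diag}(\sqrt p)\|^2=V+\sum_i(\sqrt{p_i}-\sqrt{x_i})^2.$$

By Lemma 1, the state proportional to U diag(p) U† has infidelity at most S(p).

Let q = q^{(1)}, q̃ = q^{(⌈n/2⌉)} and χ = Σ(q_i−x_i)²/x_i. Then V+χ = X₁−1. Also S(q̃) = 2−2Σ√(q̃_i x_i) ≤ I(q̃) by Lemma 2. Lemma 3 therefore gives

$$\mathbb E(V+\chi)\le K/n,\qquad \mathbb E\,e^{nS(\tilde q)/2}\le e^K.\tag{9}$$

Put t = (na_n)^{1/4}. Define √p_i to be the point of the interval [√q̃_i − t/√n, √q̃_i + t/√n] nearest to √q_i. Our estimator is the state proportional to U diag(p) U†. The vector p vanishes beyond the true rank, and it is nonzero for large n.

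Suppose first that nS(q̃) ≤ t². Then √x_i lies in the same interval, so p_i lies between q_i and x_i, and |√p_i − √x_i| ≤ 2t/√n. Each of the first r columns of L has squared norm at least a_n, so x_i ≥ a_n − V ≥ a_n − t²/n. Hence p_i/x_i → 1 uniformly, and

$$S(p)\le V+\big(\tfrac14+o(1)\big)\chi\le\tfrac34V+\big(\tfrac14+o(1)\big)(V+\chi).$$

If instead nS(q̃) > t², then S(p) ≤ 2S(q̃) + 2rt²/n ≤ (2+2r)S(q̃). Since t → ∞, (9) shows that this event contributes o(1/n) to ES(p).

Lemma 6 and (9) now give nES(p) ≤ 3J/4 + K/4 + o(1) = κ + o(1), uniformly over the class.

*Lower bounds.* Since R_n(0) ≥ R_n(a_n), it suffices to show that liminf nR_n(a_n) ≥ κ.

Fix 0 < η < 1/2, a truncation level b > 0, and ζ > 0. Use the family (7) with {1,…,r} split into singletons, so that D = J. Let α⁰_i be proportional to η^{2i} for i ≤ r, and put A₀ = diag(√α⁰).

Consider a positive semidefinite matrix P whose leading r×r block is invertible. Let Θ(P) consist of the first r columns of its Cholesky factor, rescaled so that the diagonal has unit norm. Then Θ is invariant under scaling of P. The matrix Θ(ρ_Z) has diagonal √α and off-diagonal part Z.

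The map B ↦ Θ(BB†), defined on d×d matrices, is smooth near A₀. Its derivative at A₀ in a direction E has entries

$$E_{ij}+\sqrt{\alpha^0_i/\alpha^0_j}\;\overline{E_{ji}}\qquad(i>j,\ j\le r).$$

The diagonal of this derivative is the projection of (Re E_jj)_{j≤r} orthogonally to √α⁰. The derivative thus has norm at most 1+η, so the map is (1+2η)-Lipschitz on some ball 𝓑 around A₀.

Draw α from a continuous density on the simplex supported near α⁰, and draw G independently as in Lemma 4. (If r = 1, α is constant.) Let 𝓔 be the event ‖G‖ ≤ g. Choose g ≤ η and the support of α so small that, on 𝓔, B lies in the ball concentric with 𝓑 of half its radius. Then choose v so small that P(𝓔) ≥ 1−ζ. On 𝓔 the nonzero eigenvalues of ρ_Z are bounded below, so ρ_Z belongs to the restricted class for large n.

Let u and Ẑ be the diagonal and off-diagonal parts of Θ(σ). If Θ(σ) is undefined, use Θ(A₀²). For large n, on 𝓔,

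$$(1+2\eta)^4\,n(1-F)\ge\min(n\|Z-\hat Z\|^2,b)+\min(n\|\sqrt\alpha-u\|^2,b).\tag{10}$$

This is immediate if n(1−F) ≥ 2b. Otherwise, Lemma 1 gives a matrix B′ with B′B′† proportional to σ and ‖B−B′‖ ≤ (1+η)√(1−F). For large n it lies in 𝓑, and the Lipschitz bound gives (10).

For the first term in (10), condition on α. Apply Lemma 4 with N = n+n^{2/3} to the ball of radius √(y/n) around Ẑ. This gives

$$\limsup_n\mathbb P(n\|Z-\hat Z\|^2\le y)\le\mathbb P(\Gamma_J\le y)\qquad(y>0).$$

Integrating over y, the expectation of the first term on 𝓔 has lower limit at least E min(Γ_J,b) − bζ.

For the second term, assume r > 1 and condition on a matrix G in 𝓔. Let t_j ∈ [1, 1+η] be the column norms of I+G. Then ρ_Z is a mixture of r known pure states, with weights p_j proportional to α_j t_j². So σ can be simulated from n independent draws from p.

We use the Bernstein–von Mises theorem and Anderson's lemma [16, Theorem 10.1 and Lemma 8.5]. In the multinomial model with a continuous prior density, they imply that any estimator û of √p satisfies

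$$\liminf_n\mathbb E\min(n\|\hat u-\sqrt p\|^2,b)\ge\mathbb E\min(\chi^2_{r-1}/4,\,b).$$

Multiplying coordinates by t_j and then normalizing is a (1+η)-Lipschitz map of the unit sphere, and it takes √α to √p. By Fatou's lemma, the expectation of the second term on 𝓔 has lower limit at least (1−ζ)(1+η)^{-2} E min(χ²_{r−1}/4, b).

Insert both bounds in (10). Let ζ → 0, then b → ∞, then η → 0. The result is liminf nR_n(a_n) ≥ J + (r−1)/4 = κ. ∎

## 6. Conclusion

Treating infidelity as a Procrustes loss leads to an explicit shrinker for the spectrum measured by Keyl's procedure. Its guarantee at rank r is that of pure-state estimation in dimension rd − r(r−1)/2. In high dimension, when the error is small or the rank is sublinear, no measurement can improve the leading constant. The remaining high-dimensional case is that of constant error at proportional rank.
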